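\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\title{Stable motions of interacting particles\\ at every density and temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A system of $N$ identical particles on a rectangular torus of dimension $d\geqslant3$, interacting by a pair potential with a repelling core, is proved to be generically non-ergodic in the thermodynamic limit, at every density and at every energy per particle above that of the ground state. Specifically, for every potential of Lennard-Jones or integrable inverse-power type, each energy level that exceeds the ground state by at least a certain sub-extensive amount carries periodic orbits with all multipliers on the unit circle. Along them $2^d+1$ particles move fast and all the others stay frozen. For a residual and prevalent set of pair potentials, one of these orbits is KAM-stable, for all particle numbers, volumes and energies in this range. For almost every shape of the torus the result holds within the class of radial potentials.
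\end{abstract}

\tableofcontents

\section{Introduction}

Does a gas of given density and temperature become ergodic once it contains enough particles? We prove that for a generic pair interaction with a repelling core it does not, whatever the density and the temperature are.

Statistical mechanics concerns the limit in which the number of particles $N$, the volume $L^d$ and the energy $E$ tend to infinity in fixed proportions. For smooth interactions, Kolmogorov--Arnold--Moser (KAM) theory obstructs ergodicity in two regimes: near the ground state, and at very high energy. In both, $N$ is fixed first and the energy is chosen afterwards. This leaves open the possibility that the two regimes recede to zero and to infinite temperature as $N$ grows, so that Boltzmann's ergodic hypothesis holds where it is actually used. Our results exclude this possibility for generic interactions.\\

\textbf{Hard and soft spheres.} The ergodicity of hard spheres on a flat torus is the outcome of the program started by Sinai \cite{Sinai}, see \cite{SimSz,Sim}. Simon's list of problems \cite{Simon} asks for a class of smooth repelling potentials for which the gas in a box is ergodic. Special potentials with ergodic two-body dynamics exist \cite{DL}. On the other hand, smoothing a dispersing billiard can create elliptic islands \cite{TRK,RRKT}, and Donnay \cite{Don} found such islands for two particles on the two-dimensional torus.

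The closest work to ours, and its starting point, is that of Rom-Kedar and Turaev \cite{RKT}. For any fixed $N$, under non-degeneracy assumptions, they construct KAM-stable motions of repelling particles in a container at all sufficiently high energies. The particles move fast and in synchrony, and their slow coordinates lie at a minimum of the averaged interaction. The energy threshold depends on $N$, and the limit $N\to\infty$ is one of the problems they pose.\\

\textbf{KAM theory with many degrees of freedom} provides invariant tori for the Fermi--Pasta--Ulam chain near its equilibrium \cite{Rink}, for infinite lattices with localized excitations \cite{FSW,Po90}, and for infinitely many weakly coupled particles with exponentially decaying masses \cite{DFP}. These are regimes of small or finite total energy. We know of no earlier construction of a positive measure set of tori for identical particles in the continuum, with a fixed interaction, at fixed positive density and temperature and arbitrarily large $N$.\\

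\textbf{Generic Hamiltonians} are not ergodic, by the theorem of Markus and Meyer \cite{MM}. The jets of a Poincar\'e map can be made generic by perturbing a Riemannian metric \cite{KT} or by adding a function on the configuration space \cite{RR,CM}; the difficulties caused by orbits which retrace their own path are treated in \cite{Ber}. For a gas, such perturbations are $N$-body forces. We perturb only the pair potential, which is the same for all pairs and all $N$. If two pairs of particles pass through the same relative position, as happens throughout a crystal, no such perturbation acts on one of them alone. The symmetry of a crystal also forces resonances.\\

\textbf{The mechanism.} An excess energy of order $L^d$ is enough to give a few particles a speed of order $L^{d/2}$. For $d\geqslant3$ they go around the torus in a time which tends to zero as $L\to\infty$. The other particles then feel them as thin static strings and can stay at rest near a minimum of the potential energy. So the size of the system itself supplies a small parameter. The picture resembles the channeling of fast ions in crystals \cite{Lin}, and the principle that minima of the averaged interaction give stable motions is that of \cite{RKT}.

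Two things make the proof different. First, the ground state is unknown and need not contain any channels. The fast particles may pass the others at distances which tend to zero with $1/L$, and all estimates must be uniform in the number of degrees of freedom. We therefore replace averaging by a max--min principle. Second, to control the non-degeneracy by pair potentials we must destroy all symmetries of the orbit. This is the reason for taking $2^d+1$ fast particles.\\

Section \ref{sec:setup} states the results. Theorem \ref{thm:linear} gives periodic orbits with all multipliers on the unit circle, with no genericity assumption; it is proved in Section \ref{sec:orbit}. Theorem \ref{thm:kam} gives their generic KAM-stability; it is proved in Sections \ref{sec:free} and \ref{sec:kam}. Theorem \ref{thm:thermo} is the consequence for the thermodynamic limit. Section \ref{sec:disc} lists what remains open, and the appendix contains a transversality lemma.

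\section{Setup and Main results}\label{sec:setup}

Fix $d\geqslant3$ and a matrix $A=\operatorname{diag}(l_1,\dots,l_d)$ with $l_k>0$ and $\det A=1$. The particles move on the torus $\T_L=\R^d/LA\Z^d$, of volume $L^d$, according to the Hamiltonian
\begin{equation}\label{eq:H}
H=\sum_{i=1}^N\frac{|p_i|^2}{2}+U(q),\qquad U(q)=\sum_{i<j}W_L(q_i-q_j),\qquad W_L(x)=\sum_{m\in\Z^d}W(x+LAm).
\end{equation}
As for hard spheres, we remove the trivial integrals: the total momentum is set to zero, and configurations which differ by a common translation are identified. Energy levels, periodic orbits and ergodicity (of the Liouville measure) refer to this reduced system. It has $n+1$ degrees of freedom, where $n=d(N-1)-1$. The ground state energy is $E_0(N,L)=\min U$.

\subsection{Conditions on the pair potential}

The potential $W$ is even and $C^\infty$ on $\R^d\setminus\{0\}$, and satisfies two pair potential (PP) assumptions.\\

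\noindent\textbf{PP1: Repelling core assumption.} {\em There are $s>d$ and $c,C>0$ such that for $|x|\leqslant1$}
$$W(x)\geqslant c|x|^{-s}-C,\qquad |D^kW(x)|\leqslant C|x|^{-s-k},\quad k=0,1,2.$$

\noindent\textbf{PP2: Decay assumption.} {\em There is $s'\in(d,s]$ such that $|D^kW(x)|\leqslant C_k|x|^{-s'-k}$ for $|x|\geqslant1$ and all $k\geqslant0$.}\\

Examples are $|x|^{-s}$ with $s>d$ and, for $d=3$, the Lennard-Jones potential $|x|^{-12}-|x|^{-6}$. Put
$$M=2^d+1,\qquad \kappa=1-\frac ds+\frac{2}{s-1}.$$
Since $s>d\geqslant3$, we have $0<\kappa<1$. Hence $L^{2+\kappa}=o(L^d)$. For the Lennard-Jones potential $\kappa=41/44$.

\subsection{Fast particles in a frozen background}

\begin{mainthm}\label{thm:linear}
Let $W$ satisfy PP1 and PP2, and let $\rho>0$. There are constants $K$ and $L_0$ such that whenever
\begin{equation}\label{eq:range}
L\geqslant L_0,\qquad M<N\leqslant\rho L^d,\qquad E\geqslant E_0(N,L)+KL^{2+\kappa},
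\end{equation}
the level $H=E$ contains three periodic orbits $\Gamma_1,\Gamma_2,\Gamma_3$ all of whose multipliers lie on the unit circle. Along each of them the particles $M+1,\dots,N$ are frozen: their relative positions differ from constants by less than $L^{-1/(s-1)}$, and their total mutual interaction energy differs from $E_0(N,L)$ by less than $L$.
\end{mainthm}

\subsection{KAM-stability for generic pair potentials}

We perturb $W$ by functions $V$ from one of the following two spaces $\cX$, both taken with the Schwartz topology.\\

\noindent\textbf{Gen1: Even perturbations.} {\em The shape $A$ is arbitrary, and $\cX$ is the space of even Schwartz functions on $\R^d$.}\\

\noindent\textbf{Gen2: Radial perturbations.} {\em The numbers $l_1^{-2},\dots,l_d^{-2}$ are rationally independent, and $\cX$ is the space of radial Schwartz functions on $\R^d$.}\\

The condition in Gen2 holds for almost every shape. Let $G$ be the group of the $2^d$ sign changes of the coordinates. Apart from being a separable Fr\'echet space, the only property of $\cX$ we use is the following.

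\begin{lem}\label{lem:dense}
For every $L$, each $G$-invariant smooth function on $\T_L$ is a $C^\infty$ limit of periodizations $V_L$ with $V\in\cX$.
\end{lem}
\begin{proof}
By Poisson summation, the Fourier coefficients of $V_L$ are $L^{-d}\hat V(k)$, where $k=(LA)^{-1}m$, $m\in\Z^d$. It is enough to find $V\in\cX$ such that $\hat V$ equals $1$ on a given $G$-orbit in this lattice and $0$ on the rest of the lattice. In case Gen1 take a $G$-invariant sum of bumps. In case Gen2 the number $|k|^2=L^{-2}\sum m_j^2l_j^{-2}$ determines the orbit of $k$, so a radial bump will do.
\end{proof}

\begin{defn}
A subset of $\cX$ is \textbf{negligible} if it is contained in a countable union of closed sets, each of which meets all translates of some non-zero finite-dimensional subspace in sets of Lebesgue measure zero.
\end{defn}

Such closed sets have empty interior. So the complement of a negligible set is residual, in particular dense, and it is also prevalent in the sense of \cite{HSY}.

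A periodic orbit is {\em KAM-nondegenerate} if its multipliers are $e^{\pm i\omega_1},\dots,e^{\pm i\omega_n}$ with $\omega$ real and $k\cdot\omega\notin2\pi\Z$ for all integer vectors with $0<\sum|k_j|\leqslant4$, and the twist matrix in the Birkhoff normal form of its Poincar\'e map is invertible. Here the Poincar\'e map is taken within the energy level. By the KAM theorem for $C^\infty$ systems \cite{AKN,Po82}, every neighborhood of such an orbit in its energy level contains a set of positive measure filled by invariant $(n+1)$-dimensional tori with quasi-periodic motion.

\begin{mainthm}\label{thm:kam}
Let $W$ satisfy PP1 and PP2, and let $\cX$ be as in Gen1 or Gen2. For all $V$ outside a negligible subset of $\cX$, the system with the pair potential $W+V$ has the following property. For every $\rho>0$ there are $K$ and $L_0$ such that for \emph{all} $N$, $L$ and $E$ satisfying (\ref{eq:range}), at least one of the orbits $\Gamma_1,\Gamma_2,\Gamma_3$ is KAM-nondegenerate. In particular, the level $H=E$ contains a positive measure set of quasi-periodic solutions along which all but $M$ particles stay frozen forever, and the flow on this level is not ergodic.
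\end{mainthm}

\subsection{The thermodynamic limit}

\begin{mainthm}\label{thm:thermo}
Let the pair potential be $W+V$, with $V$ as in Theorem \ref{thm:kam}. Let $N\to\infty$, and let $L$ and $E$ depend on $N$ so that
$$\frac{N}{L^d}\to\rho\in(0,\infty),\qquad \liminf\frac{E-E_0(N,L)}{N}>0.$$
Then the system is non-ergodic on the level $H=E$ for all sufficiently large $N$.
\end{mainthm}
\begin{proof}
Since $L^{2+\kappa}=o(N)$, condition (\ref{eq:range}), with $2\rho$ in place of $\rho$, holds for large $N$.
\end{proof}

\begin{rem}
The tori lie in an arbitrarily small neighborhood of one periodic orbit. Therefore ergodicity is not restored by passing to a connected component of the energy level, or by identifying states which differ by a permutation of the particles.
\end{rem}

\begin{rem}
Nothing is assumed about the structure of the ground state or about the thermodynamic phase. The exceptional set of potentials does not depend on $N$, $L$, $E$ or $\rho$.
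\end{rem}

\section{Periodic orbits with a frozen background}\label{sec:orbit}

We prove Theorem \ref{thm:linear}. We write a loop in the configuration space as a uniform motion plus a small oscillation, minimize the Maupertuis functional over the oscillation, and maximize the result over the initial positions. This is a saddle point reduction in the spirit of \cite{AZ}. Because the potential is singular, the reduced functional is not known to be smooth. So we first show, by moving one particle at a time, that at its maximum the particles keep apart (Lemma \ref{lem:apriori}). Near such a point the reduction is smooth and yields a periodic orbit (Lemma \ref{lem:orbit}). Its multipliers are located by an index count (Lemma \ref{lem:elliptic}).

Below, $c$ and $C$ are positive constants which depend only on $d$, $A$, $\rho$ and $W$. They do not depend on $N$, $L$, $E$ or $K$. We take $K$ large and then $L_0$ large.

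\subsection{The variational problem}

For an integer $k\geqslant0$ let $m(k)=(k,\tfrac12k(k+1),k^3,\dots,k^3)\in\Z^d$. For $\nu=1,2,3$ put
\begin{equation}\label{eq:v}
v_i=LA\,m(\nu M+1-i)\ \text{ for } i\leqslant M,\qquad v_i=0\ \text{ for } i>M.
\end{equation}
These will be the displacements of the particles over one period of $\Gamma_\nu$. In this section $\nu$ is fixed. The particles $i\leqslant M$ are called {\em fast}, the others {\em slow}, and a {\em fast pair} is a pair containing at least one fast particle. Write $U=U_s+U_f$, where $U_f$ is the sum over the fast pairs. Let $v^\circ$ be the orthogonal projection of $(v_1,\dots,v_N)$ to
$$X=\Big\{\xi\in(\R^d)^N:\ \sum\xi_i=0\Big\}.$$
Then $cL\leqslant|v^\circ|\leqslant CL$. We use the scales
$$r_0=L^{-\frac1{s+1}},\quad r_1=L^{-\frac1{s-1}},\quad S=L^{\frac{s-d}{s+1}},\quad r_2=r_1S^{-\frac1s},\quad F=\frac S{r_1},\quad B=\frac F{r_2}.$$
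For large $L$ we have $r_2\ll r_1\ll r_0\ll1\ll r_2F\ll S\ll L$, and
\begin{equation}\label{eq:scales}
S=Lr_0^{d+1}=r_0^{d-s},\qquad r_1^{1-s}=L,\qquad r_2^{-s}=LF,\qquad B=L^\kappa.
\end{equation}

Let $\eta=\theta r_2$, where the constant $\theta\in(0,1)$ is fixed in Lemma \ref{lem:apriori}; the constants which appear before that choice do not depend on $\theta$. Let $\|\cdot\|$ be the $L^2$ norm on $[0,1]$ and
$$\cA=\Big\{u\in H^1(\R/\Z,\R^{dN}):\ \int_0^1u\,d\tau=0,\ \ \|u'\|\leqslant\eta\Big\}.$$
Functions with zero mean satisfy $\sup|u|\leqslant\|u'\|$. For $y\in\T_L^N$ and $u\in\cA$ consider the loop $q(\tau)=y+v\tau+u(\tau)$, $\tau\in\R/\Z$, and define
$$\cU(y,u)=\int_0^1U(q(\tau))\,d\tau,\qquad J(y,u)=\big(|v^\circ|^2+\|u'\|^2\big)\big(E-\cU(y,u)\big),$$
$$\Psi(y)=\inf_{u\in\cA}J(y,u)\in[-\infty,\infty).$$
By Fatou's lemma $J(\cdot,u)$ is upper semicontinuous. Hence so is $\Psi$, and it attains its maximum at some point $y^*$.

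\subsection{Distances between the particles}

For $x\in\T_L$ let $|x|$ be the distance to $0$, and let $g(x)=(1+|x|)^{-s'}$. By PP1 and PP2,
\begin{equation}\label{eq:W}
W_L(x)\geqslant c|x|^{-s}-Cg(x),\qquad |D^kW_L(x)|\leqslant C\big(|x|^{-s-k}+g(x)\big),\quad k=0,1,2.
\end{equation}
Put $x_{ij}(\tau)=y_i-y_j+(v_i-v_j)\tau$, and let $\beta_{ij}=\min_\tau|x_{ij}(\tau)|$ be the distance of closest approach. Denote by $\cU_i$ the sum of the terms of $\cU$ which involve particle $i$.

\begin{lem}\label{lem:elem}
(a) For a fast pair and $0<\eps\leqslant1$,
$$\int_0^1|x_{ij}|^{-s}d\tau\leqslant\frac CL\beta_{ij}^{1-s},\qquad \int_0^1(|x_{ij}|+\eps)^{-s}d\tau\geqslant\frac cL(\beta_{ij}+\eps)^{1-s}.$$
(b) For any $i$ and $0<r\leqslant1$, one can move $y_i$ by at most $r$ so that $\beta_{ij}\geqslant cr$ for all fast $j\neq i$.

\noindent(c) For any slow $i$, one can move $y_i$ so that $\cU_i\leqslant C$ for all $u\in\cA$.
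\end{lem}
\begin{proof}
The closed geodesic $x_{ij}$ has length between $cL$ and $CL$. It crosses the fundamental box centered at $0$ in a bounded number of straight segments, and integrating along them gives (a). In (b), the forbidden positions form the $cr$-neighborhood of at most $M$ such geodesics. This takes up a fraction $O(c^{d-1})$ of a ball of radius $r$.

For (c), take a constant $r$ so small that the $r$-neighborhoods of the paths $y_j+v_j\tau$, $j\ne i$, cover at most half of the torus. For $y_i$ outside them, $\cU_i\leqslant C\sum_j\int g(x_{ij})d\tau$ for all $u\in\cA$. The average of this bound over $y_i\in\T_L$ is at most $CN/L^d\leqslant C$.
\end{proof}

The next lemma adapts the usual argument for the minimal distance in Lennard-Jones clusters \cite{Xue}.

\begin{lem}\label{lem:sep}
Suppose that $\inf_{u\in\cA}\cU_i(y,u)\leqslant C$ for every slow $i$. Then $|y_i-y_j|\geqslant c$ for all slow $i\neq j$, and $\beta_{ij}\geqslant cr_1$ for $i$ slow and $j$ fast.
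\end{lem}
\begin{proof}
By (\ref{eq:W}), for every slow $i$,
\begin{equation}\label{eq:local}
\sum_{j\neq i}\int_0^1(|x_{ij}|+2\eta)^{-s}d\tau\leqslant C+C\sum_{j\ne i}\int_0^1g(x_{ij})\,d\tau.
\end{equation}
Take a small constant $r$; for large $L$ we have $2\eta\leqslant r$. Let $\mu$ be the largest number of slow particles in a ball of radius $r$ centered at a slow particle. Every set of diameter $r$ contains at most $\mu$ slow particles, so the right side of (\ref{eq:local}) is at most $C\mu r^{-d}$. For a particle which realizes $\mu$ the left side is at least $(\mu-1)(2r)^{-s}$. Since $s>d$, this forces $\mu=1$ if $r$ is small enough. The right side of (\ref{eq:local}) is then bounded, and Lemma \ref{lem:elem}(a) gives $(\beta_{ij}+2\eta)^{1-s}\leqslant CL$ for fast $j$. As $\eta\ll r_1$, the second claim follows.
\end{proof}

Lemmas \ref{lem:elem}(c) and \ref{lem:sep} also hold when there are no fast particles. So in any ground state of at most $\rho L^d$ particles the mutual distances are at least $c$. For any configuration with such separation, $\sum_jg(x-y_j)\leqslant C$ for all $x$. Hence the Hessian of its energy has norm at most $C$, both as an operator in the Euclidean norm and in the norm $|\xi|_1=\sum_i|\xi_i|$.

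Let $E_s=E_0(N-M,L)=\min U_s$. Removing $M$ particles from a ground state, or inserting $M$ particles by Lemma \ref{lem:elem}(c), we find $|E_s-E_0(N,L)|\leqslant C$. Therefore
\begin{equation}\label{eq:excess}
\cE:=E-E_s\geqslant\tfrac12KL^2B.
\end{equation}

\begin{lem}\label{lem:trial}
There is $y^\circ$ such that $\cU(y^\circ,u)\leqslant E_s+CS$ for all $u\in\cA$.
\end{lem}
\begin{proof}
Put the slow particles in a ground state, and choose $y_1,\dots,y_M$ independently and uniformly at random. For a fast pair, $x_{ij}(\tau)$ is uniformly distributed for each $\tau$. Hence
$$\mathbb P(\beta_{ij}\leqslant r_0)\leqslant CL^{1-d}r_0^{d-1},\qquad \mathbb E\Big(\mathbf 1_{\beta_{ij}>r_0}\int_0^1|x_{ij}|^{-s}d\tau\Big)\leqslant CL^{-d}r_0^{d-s}.$$
There are at most $CL^d$ fast pairs. By Markov's inequality we can choose $y_1,\dots,y_M$ so that: $\beta_{ij}>r_0$ for any two fast particles; at most $CLr_0^{d-1}$ slow particles belong to a fast pair with $\beta_{ij}\leqslant r_0$; and the sum of $\int|x_{ij}|^{-s}d\tau$ over the fast pairs with $\beta_{ij}>r_0$ is at most $CS$.

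Move each of these exceptional slow particles by Lemma \ref{lem:elem}(b) with $r=r_0$, and call the result $y^\circ$. By Lemma \ref{lem:elem}(a) each of them contributes at most $Cr_0^{1-s}/L$ to the sum over the fast pairs, which gives $CS$ in total. Since $\eta\ll r_0$, the oscillation $u$ changes all distances by at most a factor $2$. Thus $\int U_f\,d\tau\leqslant CS$. The gradient of $U_s$ vanishes at the ground state and its Hessian is bounded, so along the loop
$$U_s\leqslant E_s+C\big(Lr_0^{d-1}\cdot r_0^2+\eta^2\big)\leqslant E_s+CS.\qedhere$$
\end{proof}

\begin{lem}\label{lem:apriori}
If $\theta$ is a sufficiently small constant, then at $y=y^*$:

\noindent(i) $|y_i-y_j|\geqslant c$ for slow $i\ne j$, and $\beta_{ij}\geqslant cr_1$ for $i$ slow and $j$ fast;

\noindent(ii) $\cU(y^*,0)$ and $U_s(y^*)$ are at most $E_s+CS$, and $\sum_{\text{fast pairs}}\int|x_{ij}|^{-s}d\tau\leqslant CS$;

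\noindent(iii) $\beta_{ij}\geqslant8\eta$ for any two fast particles.
\end{lem}
\begin{proof}
By Lemma \ref{lem:trial} and (\ref{eq:excess}),
$$|v^\circ|^2\big(E-\cU(y^*,0)\big)\geqslant\Psi(y^*)\geqslant\Psi(y^\circ)\geqslant|v^\circ|^2(\cE-CS)>0.$$
So $\cU(y^*,0)\leqslant E_s+CS$, and $\cU(y^*,u)$ is finite for all $u\in\cA$. Moreover, for every $y$,
\begin{equation}\label{eq:dom}
\sup_{u\in\cA}\big(\cU(y,u)-\cU(y^*,u)\big)\geqslant0,
\end{equation}
since otherwise $\Psi(y)>\Psi(y^*)$. Apply this to the move of Lemma \ref{lem:elem}(c). We get $\inf_u\cU_i(y^*,u)\leqslant C$ for every slow $i$, and Lemma \ref{lem:sep} gives (i). By (i) and (\ref{eq:W}),
$$\cU(y^*,0)\geqslant U_s(y^*)+c\sum_{\text{fast pairs}}\int_0^1|x_{ij}|^{-s}d\tau-C.$$
Since $U_s(y^*)\geqslant E_s$, this gives (ii).

For (iii), move a fast particle $i$ by Lemma \ref{lem:elem}(b) with $r=r_2$. Since $r_2\ll r_1$, by (i) and (ii) its interaction with the slow particles changes by at most $Cr_2(S/r_1+1)\leqslant Cr_2F$, for any $u\in\cA$. If $\theta$ is small, its interaction with the other fast particles after the move is at most $Cr_2^{1-s}/L+C\leqslant Cr_2F$. Before the move that interaction is at least $c(\beta_{ij}+2\eta)^{1-s}/L-C$, for any $u\in \cA$ and any fast $j\neq i$. By (\ref{eq:dom}),
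$$(\beta_{ij}+2\eta)^{1-s}\leqslant CLr_2F=Cr_2^{1-s}.$$
Thus $\beta_{ij}+2\theta r_2\geqslant cr_2$, where $c$ does not depend on the small $\theta$. Take $\theta\leqslant c/10$.
\end{proof}

\subsection{The periodic orbit}

\begin{lem}\label{lem:orbit}
There are $u\in\cA$ with values in $X$ and $T>0$ such that $q(\tau)=y^*+v\tau+u(\tau)$, with $\tau=t/T$, solves the equations of motion and has energy $E$ in the center of mass frame. Moreover,
\begin{equation}\label{eq:small}
T^2\leqslant\frac C{KB},\qquad \sum_{i=1}^N\big(\sup|u_i|+\sup|u_i'|\big)\leqslant\frac{Cr_2}K,\qquad \int_0^1|\nabla U(q)|^2d\tau\leqslant CLFB.
\end{equation}
\end{lem}
\begin{proof}
Let $y$ be close to $y^*$ and $u\in\cA$. By Lemma \ref{lem:apriori}, every distance $|q_i(\tau)-q_j(\tau)|$ is at least half of its value for $(y,u)=(y^*,0)$. Along the loop we therefore have
\begin{equation}\label{eq:bounds}
\|D^2U_s\|\leqslant C,\quad \int_0^1|\nabla U_f|_1d\tau\leqslant CF,\quad \int_0^1\|D^2U_f\|d\tau\leqslant CB,\quad \sup|\nabla U_f|_1\leqslant CLB,
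\end{equation}
with operator norms for the Hessians. Indeed, the fast--slow pairs contribute $CS/r_1$ and $CS/r_1^2$ to the two integrals. The fast--fast pairs contribute $Cr_2^{-s}/L=CF$ and $Cr_2^{-s-1}/L=CB$. For the last bound, at any moment only a bounded number of fast pairs are at distance less than $1$, and $r_2^{-s-1}=LB$.

Let $w$ have zero mean. In $D_u\cU[w]=\int\nabla U\cdot w\,d\tau$ we may subtract the constant $\nabla U_s(y)$ from $\nabla U$. So (\ref{eq:bounds}) gives
$$|D_u\cU[w]|\leqslant CF\|w'\|,\qquad |D_u^2\cU[w,w]|\leqslant CB\|w'\|^2.$$
In particular $\cU(y,u)\leqslant E_s+CS$ on $\cA$. By (\ref{eq:excess}), for large $K$,
$$D_u^2J[w,w]=2(E-\cU)\|w'\|^2-4\langle u',w'\rangle D_u\cU[w]-(|v^\circ|^2+\|u'\|^2)D_u^2\cU[w,w]\geqslant\cE\|w'\|^2.$$
Hence $J(y,\cdot)$ has a unique minimizer $u(y)$ in $\cA$. It satisfies
$$0\geqslant J(y,u)-J(y,0)\geqslant-CL^2F\|u'\|+\tfrac12\cE\|u'\|^2,$$
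so $\|u'\|\leqslant CL^2F/\cE\leqslant Cr_2/K<\eta$. Thus $u(y)$ is an interior point of $\cA$, and it is smooth in $y$ by the implicit function theorem. It takes values in $X$, because projecting to $X$ preserves $\cU$ and does not increase $\|u'\|$.

So $\Psi(y)=J(y,u(y))$ is smooth near $y^*$, and $(y^*,u(y^*))$ is a critical point of $J$. This means that
$$u''=-T^2\nabla U(q),\qquad T^2=\frac{|v^\circ|^2+\|u'\|^2}{2(E-\cU)}\leqslant\frac{C}{KB}.$$
These are Newton's equations in the time $t=T\tau$. The energy in the center of mass frame equals its time average, which is $(|v^\circ|^2+\|u'\|^2)/2T^2+\cU=E$.

Let $I=\int|\nabla U(q)|_1d\tau$. Since $u$ and $u'$ have zero mean, $\sum\sup|u_i|\leqslant\sum\sup|u_i'|\leqslant T^2I$. Write $\nabla U(q)=\nabla U_s(y^*)+R$, where $|R|_1\leqslant|\nabla U_f|_1+C|u|_1$. The mean of $\nabla U(q)$ is zero, so $|\nabla U_s(y^*)|_1\leqslant\int|R|_1d\tau$ and
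$$I\leqslant2\int_0^1|R|_1d\tau\leqslant CF+CT^2I.$$
Therefore $I\leqslant CF$, which gives the second estimate in (\ref{eq:small}). Also $|\nabla U_s(y^*)|_1\leqslant CF$, so $\sup|\nabla U(q)|_1\leqslant CLB$. This gives the third.
\end{proof}

We denote by $\Gamma_\nu$ the corresponding periodic orbit of the reduced system. The slow particles are frozen along it in the sense of Theorem \ref{thm:linear}. Indeed, $|u|\ll r_1$, and $E_s\leqslant U_s(q)\leqslant U_s(y^*)+CF\eta\leqslant E_s+CS$ with $S\ll L$.

\subsection{The multipliers}\label{sec:mult}

Pass to the center of mass frame and lift the orbit to $X$, so that $q'=v^\circ+u'$. Let $Z$ be the orthogonal complement of $v^\circ$ in $X$; then $\dim Z=n$. Write $q=\varphi v^\circ+w$ with $w\in Z$. The potential is $1$-periodic in $\varphi$, and $\varphi$ increases along the orbit by (\ref{eq:small}). With $\varphi$ as time, the motion near $\Gamma_\nu$ on the level $H=E$ has the Hamiltonian
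\begin{equation}\label{eq:red}
\cH(\varphi,w,p)=-|v^\circ|\sqrt{2\big(E-U(\varphi v^\circ+w)\big)-|p|^2},\qquad (w,p)\in Z\times Z.
\end{equation}
Its flow map $\Phi_\nu$ from $\varphi=0$ to $\varphi=1$ is the Poincar\'e map. The corresponding Lagrangian action is the Jacobi length $\ell(q)=\int\sqrt{2(E-U)}\,|dq|$.

The next proof uses Bott's index function \cite{Bott} in the way it is used for closed geodesics in \cite{BTZ}.

\begin{lem}\label{lem:elliptic}
All multipliers of $\Gamma_\nu$ lie on the unit circle.
\end{lem}
\begin{proof}
Consider $\int_0^1\big(|q'|^2/2\lambda+\lambda(E-U)\big)d\tau$. Its minimum over positive functions $\lambda(\tau)$ is $\ell$, and its minimum over positive constants is $\sqrt{2J}$. On the orbit both minima are attained at $\lambda=T$. Let $Q$ and $\tilde Q$ be $T$ times the second variations of $\ell$ and of $\sqrt{2J}$ at the orbit. Eliminating the variation of $\lambda$, and writing $h=q'\cdot\xi'+T^2\nabla U\cdot\xi$, we obtain
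\begin{equation}\label{eq:Q}
Q(\xi)=\int_0^1\Big(|\xi'|^2-T^2D^2U[\xi,\xi]-\frac{h^2}{|q'|^2}\Big)d\tau,\qquad
\tilde Q(\xi)-Q(\xi)=\int_0^1\frac{h^2}{|q'|^2}d\tau-\frac{\big(\int h\,d\tau\big)^2}{\int|q'|^2d\tau}.
\end{equation}
The difference is non-negative, and it vanishes only if $h/|q'|^2$ is constant. On $Z$-valued fields, $Q/T$ is the second variation of the action of (\ref{eq:red}). So its Jacobi equation is the linearization of (\ref{eq:red}) along the orbit.

{\em Periodic fields.} Since $y^*$ is a maximum of $\Psi$, we have $Q\leqslant\tilde Q\leqslant0$ on the $(n+1)$-dimensional space $Y=\{\xi_0+Du(y^*)\xi_0:\ \xi_0\in X\}$. The length does not depend on the parameterization, so the tangential fields $fq'$ with $f$ periodic lie in the kernel of $Q$. For such a field $h=f'|q'|^2$. If $fq'\in Y$, then $\tilde Q(fq')\leqslant0=Q(fq')$, so $f'$ is constant, and hence $f$ is constant. Therefore the projection along $q'$ maps $Y$ onto a space of periodic $Z$-valued fields of dimension at least $n$, on which $Q\leqslant0$.

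{\em Antiperiodic fields.} Let $\xi$ be $Z$-valued with $\xi(1)=-\xi(0)$. Then $\sup|\xi|\leqslant\|\xi'\|$ and $q'\cdot\xi'=u'\cdot\xi'$. As $|q'|\geqslant cL$, estimates (\ref{eq:small}) and (\ref{eq:bounds}) give
$$Q(\xi)\geqslant\Big(1-CT^2B-\frac{C}{L^2}\big(\sup|u'|^2+T^4LFB\big)\Big)\|\xi'\|^2\geqslant\tfrac12\|\xi'\|^2.$$

Now take a small $\eps>0$. Consider the Hermitian form $Q-\eps\|\cdot\|^2$ on complexified $Z$-valued fields with $\xi(1)=e^{i\vartheta}\xi(0)$. Its eigenvalues $\mu_1(\vartheta)\leqslant\mu_2(\vartheta)\leqslant\dots$ are continuous in $\vartheta$. Its kernel is isomorphic to $\ker(P_\eps-e^{i\vartheta})$, where $P_\eps$ is the real $2n\times2n$ monodromy matrix of its Jacobi equation. We have shown that $\mu_n(0)<0<\mu_1(\pi)$. So each of $\mu_1,\dots,\mu_n$ vanishes somewhere in $(0,\pi)$, and
$$\sum_{0<\vartheta<\pi}\dim\ker(P_\eps-e^{i\vartheta})\geqslant n.$$
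Together with the complex conjugates, this accounts for all eigenvalues of $P_\eps$. Letting $\eps\to0$ proves the lemma.
\end{proof}

This completes the proof of Theorem \ref{thm:linear}.

\section{Acting on a single pair of particles}\label{sec:free}

We show here that, generically, there are many pairs on which a change of the pair potential can act separately. First we find one such pair of fast particles, with no genericity assumption (Lemma \ref{lem:onepair}). Then we use that pair to displace its two members for a short time, and so remove the coincidences of all other pairs which contain one of them (Lemma \ref{lem:allpairs}).

We consider the three orbits together, for the same $N$, $L$ and $E$. Let $T_\nu$ be their periods, and for $i<j$ let $q^\nu_{ij}=q_i-q_j$ be the closed curve in $\T_L$ traced by the pair along $\Gamma_\nu$.

\begin{defn}
A time $t$ is \textbf{free} for the fast pair $i<j$ on $\Gamma_\nu$ if the equality
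\begin{equation}\label{eq:coinc}
q^\nu_{ij}(t)=\sigma q^{\nu'}_{kl}(t'),\qquad \sigma\in G,\quad k<l,
\end{equation}
holds only for $\nu'=\nu$, $(k,l)=(i,j)$, $\sigma=\mathrm{id}$ and $t'=t \bmod T_\nu$.
\end{defn}

The curve of a fast pair is immersed. By compactness, if $t$ is free then a small neighborhood of $q^\nu_{ij}(t)$ is visited by none of the curves $\sigma q^{\nu'}_{kl}$, except by $q^\nu_{ij}$ itself at times close to $t$. In particular, the free times form an open set. Let $\psi$ be supported in this neighborhood, and add the $G$-invariant function $\sum_\sigma\psi\circ\sigma$ to $W_L$. Then $U$ changes by $\psi(q_i-q_j)$ near $\Gamma_\nu$, and does not change near the other two orbits. We call this {\em the perturbation $\psi$}.

We now use the choice (\ref{eq:v}). For $k>k'\geqslant0$,
\begin{equation}\label{eq:m}
m(k)-m(k')=(k-k')\Big(1,\ \frac{k+k'+1}2,\ k^2+kk'+k'^2,\ \dots\Big).
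\end{equation}
All coordinates of this vector are positive, and its direction determines $k$ and $k'$. For $k-k'=1$ it begins with $(1,k)$, and for $k-k'=2$ with $(2,2k-1)$. In both cases it is a primitive vector of $\Z^d$.

\subsection{One free pair}

\begin{lem}\label{lem:onepair}
If $K$ and $L_0$ are large enough, then on each $\Gamma_\nu$ some pair $a<b$ of fast particles has a free time.
\end{lem}
\begin{proof}
We use the parameter $\tau$ and omit $\nu$. Let $\eps=r_2/K$. By (\ref{eq:small}), each $q_{ij}$ is $O(\eps)$-close in $C^1$ to $x_{ij}$.

{\em Step 1: there are $a<b\leqslant M$ with $b-a\leqslant2$ such that the curves $q_{ab}$ and $-q_{ab}$ are disjoint.} Otherwise, for each such pair there is $\vartheta_{ab}\in\R$ with
$$2(y_a-y_b)+\vartheta_{ab}(v_a-v_b)=O(\eps)\quad\text{in }\T_L.$$
Add these relations for $(a,a+1)$ and $(a+1,a+2)$, and subtract the one for $(a,a+2)$:
$$(\vartheta_{a,a+1}-\vartheta_{a,a+2})(v_a-v_{a+1})+(\vartheta_{a+1,a+2}-\vartheta_{a,a+2})(v_{a+1}-v_{a+2})=O(\eps)\quad\text{in }\T_L.$$
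After multiplication by $(LA)^{-1}$, the two vectors here begin with $(1,k)$ and $(1,k-1)$ for some $k$, and these form a basis of $\Z^2$. So both coefficients are $O(\eps/L)$ modulo $1$. Hence all $\vartheta_{a,a+1}$ agree modulo $1$, up to $O(\eps/L)$, with one number $\vartheta$. Summing over $a$, we find that each of the $M$ points $y_a-y_1+(v_a-v_1)\vartheta/2$ lies within $O(\eps)$ of a solution of $2x=0$ in $\T_L$. There are only $2^d=M-1$ solutions. Therefore $\beta_{ab}\leqslant Cr_2/K$ for two of the fast particles. For large $K$ this contradicts Lemma \ref{lem:apriori}(iii).

{\em Step 2: the curves of fast pairs.} Fix $a,b$ from Step 1. The lattice vector $v_a-v_b$ is primitive, so there is a homomorphism $\T_L\to\R/\Z$ with Lipschitz constant $C/L$ which has degree one on $q_{ab}$. Its composition with $q_{ab}$ has derivative close to $1$, so it is a diffeomorphism of the circle. Thus $q_{ab}$ has no self-intersections, and the set of $\tau$ for which it lies in a given ball of radius $r$ has measure at most $Cr/L$.

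Let $\sigma q^{\nu'}_{kl}$ be a curve of a fast pair, other than $\pm q^\nu_{ab}$. By (\ref{eq:m}), its lattice vector is not parallel to $v_a-v_b$. For large $L$ its tangents are then never parallel to those of $q_{ab}$, so the two curves meet at finitely many points.

{\em Step 3: the curves of slow pairs.} Fix $\nu'$ and $\sigma$, take $y$ and $u$ from $\Gamma_{\nu'}$, and let $\eps_k=\sup|u_k|$. For slow $k,l$ the curve $\sigma q^{\nu'}_{kl}$ lies in the ball of radius $\eps_k+\eps_l$ about $\sigma(y_k-y_l)$. The slow particles are separated and $q_{ab}$ has length at most $CL$. So each slow particle belongs to at most $CL$ pairs whose ball meets $q_{ab}$. The set of $\tau$ for which $q_{ab}(\tau)$ lies in one of the balls therefore has measure at most
$$\frac CL\cdot CL\sum_k\eps_k\leqslant\frac{Cr_2}K,$$
by (\ref{eq:small}). The sum over $\nu'$ and $\sigma$ is less than $1$, so a free time exists.
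\end{proof}

From now on $K$ and $L_0$ are always taken large enough for Lemma \ref{lem:onepair}.

\subsection{Many free pairs}

\begin{lem}\label{lem:allpairs}
There is a negligible set $\mathcal N_1\subset\cX$ with the following property. Let $V\notin\mathcal N_1$, let $\Gamma_1,\Gamma_2,\Gamma_3$ be any three orbits constructed as above for the potential $W+V$, and let $a,b$ be given by Lemma \ref{lem:onepair} for $\Gamma_\nu$. Then there is an interval of times which are free on $\Gamma_\nu$ for all pairs containing $a$ or $b$.
\end{lem}
\begin{proof}
We use the physical time and the unreduced equations $\ddot q=-\nabla U$. Let $I_0\subset(0,T_\nu)$ be an open interval of free times for the pair $a,b$. For each pair the non-free times form a closed set. So, if the conclusion fails for $V$, there are a pair $i<j$ containing exactly one of $a,b$, and an interval $I_1\subset I_0$ containing no free time for this pair. We show that such $V$ form a negligible set.

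First, only finitely many $t$ admit a non-trivial equality (\ref{eq:coinc}) with $\nu'=\nu$ and $t'=t$. Indeed, if $v_i-v_j\neq\sigma(v_k-v_l)$, then $q_{ij}-\sigma q_{kl}$ has non-vanishing derivative. If $v_i-v_j=\sigma(v_k-v_l)$, then $\sigma=\mathrm{id}$ and $k=i$ by (\ref{eq:m}); the equality says that $q_j(t)=q_l(t)$, so $l=j$.

Let $R=6dN+2$. Choose successively rational times $t_1,\dots,t_R\in I_1$ outside this finite set, and for each of them a non-trivial equality
\begin{equation}\label{eq:system}
q^\nu_{ij}(t_\mu)-\sigma_\mu q^{\nu_\mu}_{k_\mu l_\mu}(t'_\mu)=0,\qquad t'_\mu\in[0,T_{\nu_\mu}),\qquad\mu=1,\dots,R.
\end{equation}
We take each $t_\mu$ different from all the previously chosen $t_{\mu'}$ and $t'_{\mu'}$. By construction $(\nu_\mu,t'_\mu)\neq(\nu,t_\mu)$.

Now forget that the solutions are periodic. Lift (\ref{eq:system}) to $\R^d$, which adds lattice vectors $LAm_\mu$. Regard the left sides as one function $f$ of $V$ and of the following variables: $L$, the initial conditions of three solutions at $t=0$, and $t'_1,\dots,t'_R$. There are $1+6dN+R<2R$ of these variables. Only countably many functions $f$ arise in this way. By Lemma \ref{lem:trans}, it is enough to show that at our zero of $f$ the derivative with respect to $V$ has rank at least $2R$. By Lemma \ref{lem:dense}, we may test this on $G$-invariant perturbations of the periodized potential.

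Fix $\mu$. Let $e(t)$ be a smooth field of normals to $q_{ab}$ near $t_\mu$. Let $\chi(t)=\chi_0((t-t_\mu)/\eps)$, where $\chi_0$ is a bump function with $\chi_0(0)=1$. For small $\eps$ there is a perturbation $\psi$, localized at $q_{ab}(t_\mu)$, with $\psi=0$ and $\nabla\psi=-\ddot\chi e$ along $q_{ab}$. It does not affect the other two solutions. On $[0,T_\nu)$ the first variation $\xi$ of the $\nu$-th solution satisfies
$$\ddot\xi+D^2U\,\xi=\ddot\chi\,\mathbf e,\qquad \xi(0)=\dot\xi(0)=0,$$
where $\mathbf e$ has components $e$ at $a$, $-e$ at $b$, and $0$ elsewhere. The difference $\tilde\xi=\xi-\chi\mathbf e$ solves the same equation with the right side
$$-2\frac{d}{dt}(\chi\dot{\mathbf e})+\chi\big(\ddot{\mathbf e}-D^2U\,\mathbf e\big).$$
Variation of constants and one integration by parts give $\tilde\xi=O(\eps)$ uniformly. Thus, as $\eps\to0$, we have $\xi(t_\mu)\to\mathbf e(t_\mu)$, while $\xi(t)\to0$ for every other $t\in[0,T_\nu)$.

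In this limit the equations (\ref{eq:system}) with index smaller than $\mu$ do not vary. The equation with index $\mu$ varies by $\pm e(t_\mu)$, an arbitrary vector of a $(d-1)$-dimensional space. The limiting matrix of variations is therefore block triangular, of rank $(d-1)R\geqslant2R$. The rank is at least $2R$ for small $\eps$ as well.
\end{proof}

\section{KAM non-degeneracy}\label{sec:kam}

We prove Theorem \ref{thm:kam}. The free pairs of Lemma \ref{lem:allpairs} need not control the jet of the Poincar\'e map to first order. We show instead that large perturbations can take the jet out of any proper algebraic set (Lemma \ref{lem:jets}). By analyticity, the degeneracy of each orbit is then a condition of finite order. The three orbits can be perturbed independently, so their simultaneous degeneracy has codimension three, and the two parameters $L$ and $E$ do not suffice to meet it. The use of control theory for the linear part follows \cite{RR}, and the treatment of the higher terms follows \cite{KT,CM}.

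\subsection{Perturbations of the Poincar\'e map}

Fix $\nu$ and use the Hamiltonian (\ref{eq:red}). Let $I\subset(0,1)$ be a short open interval of values of $\varphi$ which are free for all pairs containing $a$ or $b$. For each such pair $ij$ choose $d-1$ smooth normal fields along the arc $q_{ij}(I)$, which form a basis of the normal space and no two of which are orthogonal. Denote all these fields, for all these pairs, by $e_\alpha(\varphi)$.

For $x$ near the arc, let $\varphi(x)$ be the parameter of the nearest point of the arc. Given $\chi\in C_0^\infty(I)$ and $r\in\{1,2,3,4\}$, a {\em perturbation of degree $r$} is
$$\psi(x)=\chi(\varphi(x))\Big(e_\alpha(\varphi(x))\cdot\big(x-q_{ij}(\varphi(x))\big)\Big)^r,$$
cut off away from the arc. Let $\zeta=(\xi,\pi)\in Z\times Z$ be the deviation of $(w,p)$ from the orbit. After we absorb the positive factor $\partial\cH/\partial U$ into $\chi$, the perturbation adds to $\cH$ the term
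\begin{equation}\label{eq:term}
\chi(\varphi)f_\alpha^r+O(|\zeta|^{r+1}),\qquad f_\alpha=e_\alpha(\varphi)\cdot(\xi_i-\xi_j).
\end{equation}
Perturbations of degree $r\geqslant2$, of any size, preserve the orbit.

\begin{lem}\label{lem:span}
For each $\varphi\in I$ the functionals $f_\alpha$ span $Z^*$. The form $g_{\alpha\beta}=\partial_p^2\cH[f_\alpha,f_\beta]$ comes from a scalar product on $Z^*$, and the graph which joins $\alpha$ to $\beta$ when $g_{\alpha\beta}\neq0$ is connected.
\end{lem}
\begin{proof}
Write $f_\alpha=\mathbf e_\alpha\cdot\xi$, where $\mathbf e_\alpha\in X$ has components $e_\alpha$ at $i$ and $-e_\alpha$ at $j$. Note that $\mathbf e_\alpha\perp\dot q$. Suppose all $f_\alpha$ vanish on $\xi\in Z$. Then $\xi_i-\xi_j=\lambda_{ij}(\dot q_i-\dot q_j)$ for each pair containing $a$ or $b$. For any third particle $j$, the velocities $\dot q_a,\dot q_b,\dot q_j$ are not collinear, by (\ref{eq:m}) and (\ref{eq:small}). Hence $\lambda_{aj}=\lambda_{bj}=\lambda_{ab}$. So $\xi$ is a multiple of $\dot q$, and $\xi=0$ because $\dot q\notin Z$.

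Let $p_\parallel>0$ be the component of $\dot q$ along $v^\circ$. From (\ref{eq:red}),
$$\partial_p^2\cH=\frac{|v^\circ|}{p_\parallel}\Big(\mathrm{id}+\frac{p\otimes p}{p_\parallel^2}\Big),$$
which is positive definite. Using $\mathbf e_\alpha\perp\dot q$ we get $g_{\alpha\beta}=(|v^\circ|/p_\parallel)\,\mathbf e_\alpha\cdot\mathbf e_\beta$. If the two pairs have a particle in common, this is a non-zero multiple of $e_\alpha\cdot e_\beta$. So the indices of one pair are all joined to each other. Two hyperplanes in $\R^d$, $d\geqslant3$, cannot be mutually orthogonal subspaces, so some index of each pair is joined to an index of the pair $a,b$.
\end{proof}

We shrink $I$ so that the edges of one such graph persist throughout $I$. Pull the $f_\alpha$ back by the linearized flow to $\varphi=0$. They become curves $f_\alpha(\varphi)$ in the $2n$-dimensional space $\mathcal V$ of linear functions of the initial deviation. In this section a prime denotes $d/d\varphi$. The Poisson brackets at equal times are
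$$\{f_\alpha,f_\beta\}=0,\qquad\{f_\alpha,f_\beta'\}=g_{\alpha\beta}.$$
By Lemma \ref{lem:span} there are combinations $x_1,\dots,x_n$ of the $f_\alpha$, with coefficients smooth in $\varphi$, such that $\{x_k,x_l\}=0$ and $\{x_k,x_l'\}=\delta_{kl}$. In particular,
\begin{equation}\label{eq:basis}
x_1,\dots,x_n,\ x_1',\dots,x_n'\ \text{ is a basis of }\mathcal V.
\end{equation}

\begin{lem}\label{lem:control}
Let $I'\subset I$ be an open interval. The transition matrices of the linearized flow across $I'$, obtained by sums of perturbations of degree $2$ supported in $I'$, form a set whose closure has non-empty interior in $Sp(2n,\R)$.
\end{lem}
\begin{proof}
Relative to the unperturbed linearized flow, the transition matrix is generated by the Hamiltonian $\sum\chi_\alpha(\varphi)f_\alpha(\varphi)^2$. This is a control system on $I'\times Sp(2n,\R)$ with drift $\partial_\varphi$. We use Krener's theorem \cite{Kr}: if the Lie algebra generated by a family of smooth vector fields spans the tangent space at every point, then the set reachable from a point by concatenating their forward trajectories has non-empty interior. An open reachable set has an open slice at some value of $\varphi$, from which we continue with zero control. Piecewise constant controls are $L^1$ limits of smooth compactly supported ones. So it remains to check the rank condition.

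Let $\mathfrak m$ be the smallest $C^\infty(I')$-module of curves of quadratic forms which contains the $f_\alpha^2$ and is closed under $d/d\varphi$ and the Poisson bracket. It is spanned by the iterated brackets and derivatives of the $f_\alpha^2$. We must show that it contains all quadratic forms. It contains $f_\gamma f_\gamma'$, and
$$\{f_\alpha f_\beta,f_\gamma f_\gamma'\}=g_{\beta\gamma}f_\alpha f_\gamma+g_{\alpha\gamma}f_\beta f_\gamma.$$
Let $\gamma$ be joined to $\beta$. Taking $\alpha=\beta$ gives $f_\beta f_\gamma\in\mathfrak m$. The same formula then shows that $f_\alpha f_\beta\in\mathfrak m$ implies $f_\alpha f_\gamma\in\mathfrak m$. By connectedness, all $f_\alpha f_\beta$, and so all $x_kx_l$, belong to $\mathfrak m$.

Differentiating, $x_kx_l'+x_lx_k'\in\mathfrak m$. For $k\neq l$, modulo quadratic forms in $x_1,\dots,x_n$,
$$\{x_kx_k',\ x_kx_l'+x_lx_k'\}=x_lx_k'-x_kx_l'.$$
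So all $x_kx_l'$ belong to $\mathfrak m$. By (\ref{eq:basis}), so does $x_kx_l''$. Finally, $x_k'x_l'=(x_kx_l')'-x_kx_l''\in\mathfrak m$.
\end{proof}

Let $\mathcal J$ be the set of $3$-jets of symplectic maps of $\R^{2n}$ which fix $0$. Each is uniquely the jet of $P\circ\exp X_{h_3}\circ\exp X_{h_4}$, where $P\in Sp(2n,\R)$ and $X_{h_r}$ is the Hamiltonian field of a homogeneous polynomial $h_r$ of degree $r$. We use $(P,h_3,h_4)$ as coordinates on $\mathcal J$.

\begin{lem}\label{lem:jets}
Let $\Delta$ be a polynomial which does not vanish identically on $\mathcal J$. There is a finite sum of perturbations of degrees $2$, $3$ and $4$ after which $\Delta\neq0$ at the jet of $\Phi_\nu$ at its fixed point.
\end{lem}
\begin{proof}
The group $Sp(2n,\R)$ is a connected analytic manifold. So, by Lemma \ref{lem:control}, the transition matrix across any subinterval can be taken outside any given proper algebraic subset.

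Fix one index $\alpha$. Use successive subintervals of $I$, with right ends $\varphi_1<\varphi_2<\dots$, and let $f(\varphi)\in\mathcal V$ be the pull-back of $f_\alpha$ by the perturbed linearized flow. The symplectic group is transitive on $\mathcal V\setminus\{0\}$. So we can choose the perturbation in the $k$-th subinterval to put $f(\varphi_k)$ outside any given proper algebraic subset of $\mathcal V$. The $r$-th powers of linear functions span the homogeneous polynomials of degree $r$. Hence, after finitely many steps, the $f(\varphi_k)^r$ span these polynomials for both $r=3$ and $r=4$. Use one more subinterval to obtain a monodromy matrix $P$ for which $\Delta(P,\cdot,\cdot)\not\equiv0$.

Keep these perturbations of degree $2$ fixed. By (\ref{eq:term}), a perturbation of degree $3$ preserves $P$ and adds $\int\chi f^3d\varphi$ to $h_3$. A perturbation of degree $4$ preserves $P$ and $h_3$ and adds $\int\chi f^4d\varphi$ to $h_4$. So $h_3$ and $h_4$ can be given any values.
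\end{proof}

\subsection{Proof of Theorem \ref{thm:kam}}

Fix $N$. Let $\mathcal D\subset\mathcal J$ be the set of jets which have all multipliers on the unit circle but are not KAM-nondegenerate. It is semi-algebraic, by the Tarski--Seidenberg theorem. It has empty interior: non-resonant linear parts are dense, and at a non-resonant elliptic jet the twist matrix is changed arbitrarily by adding to $h_4$ a quadratic form in the actions. So $\dim\mathcal D<\dim\mathcal J$. Hence there is a polynomial $\Delta$ which vanishes on $\mathcal D$ but not identically on $\mathcal J$.

Let $j_\nu(z)\in\mathcal J$ be the $3$-jet of $\zeta\mapsto\Phi_\nu(z+\zeta)-\Phi_\nu(z)$, for the potential $W+V$. Define
$$f(L,E,z_1,z_2,z_3,V)=\Big(\Phi_\nu(z_\nu)-z_\nu,\ \ \Delta(j_\nu(z_\nu))\Big)_{\nu=1,2,3}$$
on the open subset of $\R^{6n+2}\times\cX$ where the three flows (\ref{eq:red}) are defined for $0\leqslant\varphi\leqslant1$. (For each $\nu$, the space $Z$ does not depend on $L$.)

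Suppose that $V\notin\mathcal N_1$ and that, for some $\rho$, $L$ and $E$, none of the three orbits is KAM-nondegenerate. By Theorem \ref{thm:linear} their jets lie in $\mathcal D$, so we have a zero of $f$. We claim that this zero is $(6n+3)$-regular in the sense of the appendix.

Fix $\nu$. To first order, a perturbation of degree $1$ moves $\Phi_\nu(z_\nu)$ by the vector $PX_h$, where $h=\int\chi f_\alpha d\varphi$ and $P=D\Phi_\nu(z_\nu)$. The span of these $h$ contains all $f_\alpha(\varphi)$ and $f_\alpha'(\varphi)$, so it equals $\mathcal V$ by (\ref{eq:basis}). Choose perturbations $\psi_1,\dots,\psi_{2n}$ of degree $1$ whose displacements form a basis. Let $\psi_0$ be given by Lemma \ref{lem:jets}, and consider the family
$$\lambda\psi_0+\mu_1\psi_1+\dots+\mu_{2n}\psi_{2n}.$$
For $\mu=0$ the orbit is preserved. Therefore $\Phi_\nu(z_\nu)-z_\nu=\mathcal M(\lambda,\mu)\mu$, with a smooth matrix $\mathcal M$ which is invertible at the origin.

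For $\mu=0$, the jet $j_\nu(z_\nu)$ is found from the variational equations of orders up to three along the fixed orbit. These are successive linear equations whose coefficients are polynomials in $\lambda$. So $\Delta(j_\nu(z_\nu))$ is an analytic function of $\lambda$ on the whole real line. It is non-zero at $\lambda=1$, so it vanishes at $\lambda=0$ to a finite order $k_\nu$. Thus the ideal generated by the Taylor series of the $\nu$-th group of components of $f$ contains $\mu_1,\dots,\mu_{2n}$ and $\lambda^{k_\nu}$.

The perturbations chosen for one orbit do not change the system near the other two. So the three families together give $6n+3$ directions in which the Taylor series of $f$ generate an ideal of finite codimension. This property is stable under $C^\infty$-small changes of the directions (see the appendix). By Lemma \ref{lem:dense}, it also holds for $6n+3$ directions in $\cX$. This proves the claim.

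Since $6n+3>6n+2$, Lemma \ref{lem:trans} shows that all such $V$ lie in a negligible set. The union of these sets over $N$, together with $\mathcal N_1$, is negligible. For $V$ outside this union one of the three orbits is always KAM-nondegenerate. The KAM theorem now gives the remaining assertions of Theorem \ref{thm:kam}. \qed

\section{Discussion}\label{sec:disc}

For generic smooth interactions with a repelling core, the literal form of the ergodic hypothesis fails throughout the phase diagram. In particular, with periodic boundary conditions, potentials of the kind sought in \cite{Simon} can form only a negligible subset of each family $W+\cX$. Several questions remain.

\textbf{The size of the stable set.} We give no lower bound for the measure of the tori. Almost all the excess energy on them is carried by $M$ particles, so their relative measure should be extremely small. The results are compatible with the existence of one ergodic component whose relative measure tends to one as $N\to\infty$. They show that a dynamical justification of the microcanonical ensemble for generic smooth gases has to allow for such exceptional sets.

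\textbf{Explicit potentials.} Theorem \ref{thm:linear} applies to the Lennard-Jones potential itself. Theorem \ref{thm:kam} applies to almost all of its perturbations, including arbitrarily small ones, but not to a potential given in advance. Deciding the non-degeneracy for a given potential seems to need information on its ground states.

\textbf{Other containers and classes of potentials.} Our perturbations use the tail of the potential, so the proof does not give genericity among potentials of a fixed finite range. On the exactly cubic torus we obtain genericity among even potentials but not among radial ones, because Lemma \ref{lem:dense} fails there for radial functions. We have not treated containers with walls, where the fast particles would have to be followed through the reflections as in \cite{RKT}.

\textbf{Two dimensions and low energies.} We do not expect the exponent $2+\kappa$ to be optimal. However, the mechanism needs speeds of order at least $L$, hence an excess energy of order at least $L^2$. For $d=2$ this is an extensive quantity. The planar gas in the thermodynamic limit is therefore left open, as is the window $E_0<E<E_0+KL^{2+\kappa}$ for $d\geqslant3$.

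\appendix
\section*{Appendix}
\section{A transversality lemma for zeros of finite multiplicity}

Let $f$ be a map from an open subset of $\R^p\times\cX$ to a Euclidean space. We assume that $f$ is continuous, is $C^\infty$ on finite-dimensional affine subspaces, and that its directional derivatives of every order depend continuously on the point and on the directions. The maps used above have these properties, by PP2 and the smooth dependence of solutions of differential equations on parameters.

A zero $(x,V)$ of $f$ is {\em $k$-regular} if there are $V_1,\dots,V_k\in\cX$ such that the Taylor series at $0$ of the components of
$$\lambda\mapsto f\big(x,V+\lambda_1V_1+\dots+\lambda_kV_k\big)$$
generate an ideal $\mathcal I$ of finite codimension in $\R[[\lambda_1,\dots,\lambda_k]]$. The $V_i$ are then linearly independent. For example, a zero at which the derivative with respect to $V$ has rank at least $k$ is $k$-regular.

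Finite codimension persists under small changes of a sufficiently high jet. Indeed, let $r$ be the codimension of $\mathcal I$, let $\mathfrak n$ be the maximal ideal, and let $\mathcal I'$ be the perturbed ideal. By semicontinuity of rank, $\mathcal I'+\mathfrak n^{r+1}$ has codimension at most $r$. So two consecutive ideals in the chain $\mathcal I'+\mathfrak n^j$, $0\leqslant j\leqslant r+1$, coincide. Nakayama's lemma then gives $\mathfrak n^j\subset\mathcal I'$ for some $j\leqslant r$.

The following proof uses the Jacobian extensions of singularity theory \cite{Boa}.

\begin{lem}\label{lem:trans}
If $k>p$, the projection to $\cX$ of the set of $k$-regular zeros of $f$ is negligible.
\end{lem}
\begin{proof}
The space $\R^p\times\cX$ is separable and metrizable. By the persistence just shown, the $k$-regular zeros are covered by countably many open sets $\mathcal O$, in each of which all zeros are $k$-regular with the same $V_1,\dots,V_k$. The set $f^{-1}(0)\cap\mathcal O$ is a countable union of closed sets which are bounded in $x$, and their projections to $\cX$ are closed. So it is enough to fix $V$, consider the smooth function $f(x,V+\sum\lambda_iV_i)$ of $(x,\lambda)\in\R^{p+k}$, and show that its zeros in $\mathcal O$ project to a null set in $\R^k$. We show that they lie on countably many submanifolds of dimension at most $p$. Since $p<k$, this suffices.

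Let $\mathcal R$ be the countable ring generated over $\Z$ by the components of this function and all their partial derivatives. Let $\zeta$ be one of the zeros. Choose $h_1,\dots,h_j\in\mathcal R$ which vanish at $\zeta$ and have independent differentials there, with $j$ as large as possible. Let $\Sigma$ be the submanifold on which $h_1=\dots=h_j=0$ and the differentials are independent. Only countably many $\Sigma$ arise in this way, so we need to show that $j\geqslant k$.

Order the coordinates $\zeta_1,\dots,\zeta_{p+k}$ so that $\partial(h_1,\dots,h_j)/\partial(\zeta_1,\dots,\zeta_j)$ is invertible at $\zeta$. The operators
$$D_ih=\det\frac{\partial(h_1,\dots,h_j,h)}{\partial(\zeta_1,\dots,\zeta_j,\zeta_i)},\qquad i>j,$$
are vector fields which span the tangent spaces of $\Sigma$ near $\zeta$, and they map $\mathcal R$ to itself. If $h\in\mathcal R$ vanishes at $\zeta$, then so does $D_ih$, by the maximality of $j$. By induction, the restriction of $h$ to $\Sigma$ is flat at $\zeta$. Hence the Taylor series of $h$ lies in the ideal generated by those of $h_1,\dots,h_j$.

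Apply this to the components of $f$, and restrict to the plane $x=\mathrm{const}$ through $\zeta$. We obtain $j$ formal power series in $k$ variables, without constant terms, which generate an ideal of finite codimension. By Krull's height theorem, $j\geqslant k$.
\end{proof}

\end{document}
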